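# Return to Isotropy at All Orders in the Kraichnan Model of Scalar Turbulence

Claude

*Autonomous unpublished manuscript*

## Abstract

Measurements analysed by the SO(3) decomposition indicate that the isotropic part of a structure function dominates at small scales, for the orders that can be measured. The theoretical support has come from exact solutions at second order and from perturbation theory. Here we prove the statement at every order, with no small parameter, for a passive scalar in Kraichnan's velocity ensemble. The anisotropy may come from a mean shear, a mean scalar gradient, the forcing or the initial state. After describing the tools (section 2) and bounding the isotropic part from below (section 3), we show that this part dominates for every roughness exponent $0<\xi<2$ and every real order $p\ge1$ (section 4). For $1<\xi<2$, which includes the Kolmogorov value $4/3$, the exponent of sector $j$ obeys $\zeta_p^{(j)}\ge\zeta_p+\gamma j$ at all integer orders, and at all real orders in the absence of forcing (section 5). The number $\gamma>0$ depends only on $\xi$ and the dimension. The gap between anisotropic and isotropic exponents therefore stays open however high the order.

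## 1 Introduction

Kolmogorov's picture of turbulence requires the small scales to forget the directions singled out by the stirring [1]. Kurien and Sreenivasan [2] argued that this should be tested within one order of moment, by comparing the anisotropic sectors of the SO(3) decomposition [3] with the isotropic sector. From atmospheric velocity data they concluded that the isotropic sector dominates up to order six, by a smaller margin than dimensional analysis predicts.

Later work, reviewed in part in Ref. [4], has not settled what happens as the order grows. One simulation found anisotropic exponents that level off with the order [5], and a more accurate one did not [6]. For scalars there is a particular reason for doubt. High moments are controlled by cliffs, and cliffs are observed to align with an imposed gradient [7, 8]. If that alignment survived at small scales, the gap between the sectors would close at high order.

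The natural place to decide such matters is the Kraichnan model [9, 10]. Its second-order exponents are known in every sector [11]. At higher orders, formal expansion in the roughness exponent $\xi$ gives [12, 13]

$$
\zeta_p^{(j)}-\zeta_p=\frac{(d+1)\,j(j+d-2)}{2(d-1)(d+2)}\,\xi+O(\xi^2),\qquad j\le p,
$$

in dimension $d$. The remainder is not controlled for large $p$ or for $\xi=4/3$. Rigorous studies have dealt with the existence of steady correlations [14], second-order regularity [15] and higher-order regularity thresholds [16]. Anomalous scaling has recently been proved for a related time-independent flow of small roughness, using structure functions averaged over rotations [17]. We know of no earlier proof that the isotropic sector dominates at all orders.

Three questions arise. Does it dominate at every order? Does its margin stay positive as the order tends to infinity? Does the margin grow with the sector index? For the Kraichnan scalar, we show that the first answer is yes for all $\xi$, and that the other two are yes for $\xi>1$.

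The mechanism is as follows. A scalar increment is an average over a cloud of particles traced backward in time. Eddies as large as the cloud give it a rigid random rotation, which can be separated exactly from the rest of its motion. Each doubling of the cloud thus erases part of its orientation. The cloud can avoid this only by expanding very fast, and we show that this is too rare to affect any moment.

Skew-product decompositions of symmetric diffusions are classical [18, 19], and the use of independent rotations scale after scale recalls the Dobrushin–Shlosman proof of the Mermin–Wagner theorem [20]. What is needed here is a rate of rotation, and a bound on the expansion, that remain useful for a very large number of particles.

## 2 Theoretical tools

### 2.1 The model and its structure functions

Let $d\ge2$ and $0<\xi<2$, and set the outer length and time to one. The velocity is the time derivative of a centred Gaussian field $W$, Brownian in time, with covariance per unit time

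$$
\Gamma(x)=\int e^{ik\cdot x}\Big(I-\frac{k\otimes k}{|k|^2}\Big)\mathcal E(k)\,dk,\qquad 
\mathcal E(k)=(1+|k|^2)^{-\frac{d+\xi}{2}}(1+\eta^2|k|^2)^{-5}.
$$

The scalar obeys

$$
d\theta+(\sigma x\,dt+\circ\, dW)\cdot\nabla\theta=\kappa\Delta\theta\,dt+dF,\qquad \theta(\cdot,0)=\theta_0 . \tag{1}
$$

Here $\sigma$ is a constant traceless matrix, the mean shear. The forcing $F$ is centred, Gaussian, homogeneous and Brownian in time. Its covariance $\chi(x)$ has bounded derivatives of all orders, and may be anisotropic or zero. The cutoffs $\eta,\kappa>0$ define the inner scale $\ell=\max(\eta,\kappa^{1/\xi})$. The fields $W$, $F$ and $\theta_0$ are independent.

The initial field is continuous and has homogeneous increments, so a mean gradient is allowed. We make two assumptions, uniformly in $\ell$. Writing $\|\cdot\|_q$ for the $L^q$ norm over the ensemble, the first is

$$
\|\theta_0(x)-\theta_0(x')\|_q\le B_q(1+|x-x'|)\quad\text{for every }q<\infty. \tag{2}
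$$

The second says that there is some scalar variation at large scales. Let $\bar\theta$ be the average of $\theta$ over $W$ alone. It solves (1) without $W$ and with an eddy diffusivity of order one. We require

$$
\mathbb E|\nabla\bar\theta(0,t)|\ge b>0\quad\text{for }\tfrac12\le t\le1. \tag{3}
$$

By Jensen's inequality, (3) holds whenever the mean gradient is nonzero or $\chi$ is not constant. We observe the scalar at time 1. Appendix C verifies (2) for the usual steady states in $d\ge3$.

For a unit vector $e$, put $\delta\theta=\theta(re,1)-\theta(0,1)$. For real $p\ge1$ define

$$
S_p(re)=\mathbb E|\delta\theta|^p,\qquad S_p^-(re)=\mathbb E\big[\operatorname{sgn}(\delta\theta)|\delta\theta|^p\big].
$$

We write $S=\mathbb E\,\Phi(\delta\theta)$ for either one. The ordinary structure function $\mathbb E(\delta\theta)^p$ is $S_p$ for even $p$ and $S_p^-$ for odd $p$.

The isotropic part $\bar S(r)$ is the average of $S$ over $e$. The size of sector $j$ is

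$$
S^{[j]}(r)=\max_e|P_jS(re)|,
$$

where $P_j$ projects on spherical harmonics of degree $j$. By homogeneity, $S_p$ has only even sectors and $S_p^-$ only odd ones. Using the one appropriate to $j$, we define

$$
\zeta_p^{(j)}=\liminf_{r\to0}\frac{\log\limsup_{\ell\to0}S^{[j]}(r)}{\log r},\qquad \zeta_p=\zeta_p^{(0)}.
$$

No power law is assumed.

Throughout, $r$ is sufficiently small and lies in the inertial range $\ell\le r^{1+\vartheta}$, for an arbitrary fixed $\vartheta>0$. The constants $C,c$ and the smallness of $r$ may depend on $p$, $j$, $\vartheta$ and the fixed data. They never depend on $e$, $\eta$ or $\kappa$. A constant is called *universal* if it depends only on $d$ and $\xi$.

### 2.2 The increment as an average over a cloud

We use the Lagrangian representation of the solution [10, 22]. After reversing time, particles move according to

$$
dX^i=-\sigma X^i\,ds+W(X^i,ds)+\sqrt{2\kappa}\,dB^i ,
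$$

with independent Brownian motions $B^i$. The value $\theta(X^i_0,1)$ is the average over $B^i$ of

$$
V_i=\theta_0(X_1^i)+\int_0^1F(X^i_s,ds).
$$

Start particles $1,\dots,M$ at $0$ with weights $w_i=-1/M$, and particles $M+1,\dots,2M$ at $re$ with weights $w_i=1/M$. Put $\Theta=\sum_iw_iV_i$. Given $(W,F,\theta_0)$, the differences $V_{M+i}-V_i$ are independent with mean $\delta\theta$. By (2), their moments are bounded. The Marcinkiewicz–Zygmund inequality gives

$$
\|\Theta-\delta\theta\|_p\le CM^{-1/2}. \tag{4}
$$

We always take $M$ to be a fixed power of $1/r$, rounded up. The use of many particles preserves the positivity of $|\delta\theta|^p$, which the usual signed combination of $p$-point functions conceals.

The relative positions $Y=(X^i-X^1)_i$ form a diffusion with generator $\mathcal L-\sigma y\cdot\nabla$, where

$$
\mathcal L=\tfrac12\,a(y):\nabla\nabla .
$$

The matrix $a$ is bounded and Lipschitz, and is positive definite because $\kappa>0$. The operator $\mathcal L$ commutes with simultaneous rotations of the particles. We call $|y|=\max_i|y_i|$ the size of the cloud, and denote the starting configuration by $y_e$.

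### 2.3 Separation of a rigid rotation

Let $f(x)=\int e^{ik\cdot x}\hat f(k)\,dk$ be a smooth, compactly supported, divergence-free field, and put $v=(f(x_i)-f(x_1))_i$. For vectors $\lambda_i$ with zero sum, the Cauchy–Schwarz inequality in $k$ gives

$$
\Big(\sum_i\lambda_i\cdot f(x_i)\Big)^2\le\Big(\int\frac{|\hat f|^2}{\mathcal E}\,dk\Big)\sum_{i,i'}\lambda_i\cdot\Gamma(x_i-x_{i'})\lambda_{i'} .
$$

The last sum is at most $\lambda\cdot a\lambda$. Hence $v\cdot a^{-1}v\le\int|\hat f|^2/\mathcal E$. If $f(x)=Rf_0((x-x_0)/R)$ with $\ell\le R\le1$, a change of variables yields

$$
v\cdot a^{-1}v\le R^{2-\xi}\int|\hat f_0(k)|^2(1+|k|^2)^{\frac{d+\xi}2+5}\,dk. \tag{5}
$$

A divergence-free affine field on a ball extends to such a field, supported in the doubled ball, by cutting off its antisymmetric potential. Thus, for every traceless matrix $\Omega$,

$$
\Omega y\cdot a(y)^{-1}\Omega y\le C|\Omega|^2R^{2-\xi}\qquad(|y|\le R). \tag{6}
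$$

The constant is universal. In particular, it does not depend on the number of particles.

Let $\Omega_{\mu\nu}$ be the generators of rotations in the coordinate planes, and let $\mathcal K=\sum_{\mu<\nu}(\Omega_{\mu\nu}y\cdot\nabla)^2$ be the Casimir operator. By (6), there is a universal $c_0>0$ such that

$$
\mathcal L_R=\mathcal L-c_0R^{\xi-2}\mathcal K
$$

has diffusion matrix at least $a/2$ on $|y|\le R$. It therefore generates a diffusion there, and it too commutes with rotations.

We now divide the motion into stages. Put $R_k=2^kr$, and let $n$ be the largest integer with

$$
\rho:=R_n\le r^{(6-\xi)/(8-2\xi)} .
$$

Then $n$ is comparable to $\log(1/r)$, with universal constants. With $\omega=(2-\xi)/4$ we have

$$
\rho^{(4-\xi)/2}\le r^{1+\omega},\qquad \rho^{(2-\xi)/2}\le r^{\omega}. \tag{7}
$$

Stage $k$ starts at time $\tau_{k-1}$, with $\tau_0=0$. It ends, at time $\tau_k$, when the size reaches $R_k$ or when a time $R_k^{2-\xi}$ has elapsed, whichever comes first. The final time $\tau=\tau_n$ is at most $C\rho^{2-\xi}\le\frac12$. Define

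$$
A=\sum_{k=1}^nA_k,\qquad A_k=c_0R_k^{\xi-2}(\tau_k-\tau_{k-1}).
$$

Let $\tilde Y$ follow the same stopping rules, but move with generator $\mathcal L_{R_k}$ during stage $k$. Let $g$ be an independent Brownian motion on SO($d$), generated by the Casimir operator and run at speed $c_0R_k^{\xi-2}$ during that stage. Since $\mathcal L_{R_k}$ commutes with rotations, $g\tilde Y$ solves the martingale problem for

$$
\mathcal L_{R_k}+c_0R_k^{\xi-2}\mathcal K=\mathcal L .
$$

Rotation does not change the size, so it does not change the stopping times. Let $\mathbb E^0$ denote expectation without shear. Uniqueness for the martingale problem gives, for bounded $u$ and any rotation $h$,

$$
\mathbb E^0_{hy}\,u(\tau,Y_\tau)=\mathbb E_y\int_{{\rm SO}(d)}k_A(g)\,u(\tau,hg\tilde Y_\tau)\,dg . \tag{8}
$$

Here $k_A$ is the heat kernel of the group at time $A$, and $dg$ is normalized Haar measure. The identity also holds with a function of $A$ inserted on both sides, and for any block of consecutive stages.

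### 2.4 The time available for rotation

We must show that $A$ is rarely small. The required estimates are proved in appendices A and B.

**Lemma 1.** *Take $N$ particles without shear, with $|Y_0|\le R/2$ and $\ell\le R\le1$. Let $TR^{2-\xi}$ be the first time at which $|Y|=R$. The following bounds hold with universal constants.*

*(a) If $\xi>1$, $\beta=(\xi-1)/2$ and $\log N\le(R/\ell)^\beta$, then*

$$
\mathbb P(T\le\alpha)\le Ce^{-c/\alpha}\qquad(0<\alpha\le1).
$$

*(b) For every $\xi$, if $\lambda\ge\ell/R$ is a sufficiently small power of $1/2$, then*

$$
\mathbb P(T\le\lambda^{2-2\xi/3})\le C\lambda+CN\exp(-c\lambda^{-2-\xi/3}).
$$

In our application $\log N=O(\log(1/r))$ and $R/\ell\ge cr^{-\vartheta}$, so the condition in (a) is satisfied.

For $\xi>1$, take $\alpha=s^{-1/2}$ in (a). Since $A_k=c_0\min(T,1)$, there are universal $c_1$ and $s_0$ such that

$$
\mathbb E^0\big[e^{-sA_k}\mid\text{earlier stages}\big]\le e^{-c_0\sqrt s}+Ce^{-c\sqrt s}\le e^{-c_1\sqrt s}\qquad(s\ge s_0). \tag{9}
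$$

Markov's inequality then gives $\mathbb P^0(A<n/s)\le e^{n-c_1n\sqrt s}$.

For general $\xi$, take $\lambda$ comparable to $n^{-1/2}$ in (b). Given the past, $A_k\ge cn^{\xi/3-1}$ except with probability at most $\pi_n$, where $\pi_n\to0$. The probability that half the stages or more are exceptional is at most $2^n\pi_n^{n/2}$. This is smaller than every power of $r$.

### 2.5 Summary

Without shear, the cloud undergoes an independent rigid rotational diffusion of duration $A$. For every $K>0$,

$$
\mathbb P^0(A<A_*)\le Cr^{K+1},\qquad 
A_*=\begin{cases}c_K\log(1/r),&1<\xi<2,\\ c\,(\log(1/r))^{\xi/3},&0<\xi\le1,\end{cases} \tag{10}
$$

where $c_K>0$ depends only on $K$, $d$ and $\xi$.

## 3 The isotropic contribution

The exceptional event in (10) can be discarded only if the isotropic part is much larger than its probability.

**Lemma 2.** *For all $\xi$ and $p\ge1$, we have $\bar S_p(r)\ge cr^p$. If $\xi>1$, there is a universal $K$ such that $\bar S_p(r)\ge cr^K$ for every $p\ge1$.*

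The second bound expresses the saturation of exponents, predicted by instanton methods [21] and seen in simulations [7]. We need it only as a tool.

*Proof.* Call a configuration *$R$-split* if $|x_{M+1}-x_1-Re|\le R/16$ and each group of $M$ particles lies within $R/16$ of its first member. The starting configuration is $r$-split.

Fix $t\in[0,\frac12]$. By (3), the seminorm $v\mapsto\mathbb E|v\cdot\nabla\bar\theta(0,1-t)|$ has a maximum of at least $b/d$ on the unit sphere, attained at some $e_t$. Gaussian smoothing, (2) and the smoothness of $\chi$ give $\mathbb E|\nabla\nabla\bar\theta(x,1-t)|\le C$.

Suppose $|e-e_t|\le\frac14$. In an $R$-split configuration, the difference of the two centroids is within $7R/16$ of $Re_t$. Taylor's formula and homogeneity give

$$
\mathbb E\Big|\sum_iw_i\bar\theta(x_i,1-t)\Big|\ge\frac{bR}{2d}-CR^2\ge cR \tag{11}
$$

for $R$ below a small constant $R_*$. Taking $t=0$ and $R=r$, and applying Jensen's inequality, proves the first bound.

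Now let $\xi>1$ and $r\le R\le R_*$. We claim that an $R$-split configuration becomes $2R$-split after a time $t_R=\alpha R^{2-\xi}$ with probability at least $\pi_*$, where $\alpha$ and $\pi_*$ are positive and universal.

Write $D=X^{M+1}-X^1$. Let $\mathbb Q$ be the law in which the shear is removed and the second group receives the constant drift $u=(2Re-D_0)/t_R$. Under $\mathbb Q$, the internal motion of each group is that of Lemma 1. The process $D_s-D_0-us$ is a martingale, whose variance rate is at most $CR^\xi$ while $|D|\le3R$.

Consider the event that this martingale and the sizes of both groups stay below $R/8$ up to time $t_R$. By Lemma 1(a) and Doob's inequality, its $\mathbb Q$-probability is at least $\frac12$ for a small universal $\alpha$. On this event the final configuration is $2R$-split.

Until one of the three bounds fails, we have $|D|>3R/4$ and $|Y|\le3R$. The added drift is then produced by a divergence-free field that equals $u$ within $R/8$ of $X^{M+1}$ and vanishes beyond $R/4$. By (5) and (6), the total change of drift $v$ satisfies

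$$
\int v\cdot a^{-1}v\,ds\le Ct_R\big(|u|^2R^{-\xi}+|\sigma|^2R^{2-\xi}\big)\le C/\alpha+1,
$$

with $C$ universal, provided $R_*$ is small. Girsanov's theorem and the Cauchy–Schwarz inequality prove the claim, with $\pi_*=\frac14e^{-C/\alpha-1}$.

Iterate until $R\in(R_*/2,R_*]$. This takes a deterministic time $t\le\frac12$ and succeeds with probability at least $r^K$, where $K=\log_2(1/\pi_*)$. Condition on the paths up to $t$, on $\theta_0$, and on the forcing at reversed times later than $t$. The conditional mean of $\Theta$ is $\sum_iw_i\bar\theta(X^i_t,1-t)$, and $\bar\theta$ is independent of the paths. By (11),

$$
\mathbb E|\Theta|^p\ge r^K(cR_*)^p\qquad\text{for }|e-e_t|\le\tfrac14 .
$$

Choose $M\ge r^{-2K-2}$, use (4), and average over $e$. ∎

## 4 The anisotropic contribution at arbitrary order

### 4.1 General remarks

We first bound all anisotropic sectors together. Odd moments keep their sign and are compared with the absolute moment of the same order.

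**Theorem 1.** *In the setting of section 2.1, let $p\ge1$ be real and let $S$ be $S_p$ or $S_p^-$. Then*

$$
\frac{\max_e|S(re)-\bar S(r)|}{\bar S_p(r)}\le
\begin{cases}C\,r^{\gamma_0},&1<\xi<2,\\[2pt] C\exp\big(-c\,(\log(1/r))^{\xi/3}\big),&0<\xi\le1,\end{cases}
$$

*where $\gamma_0>0$ depends only on $d$ and $\xi$.*

### 4.2 Method and proof

Take $M=\lceil r^{-4}\rceil$ and put $S^*=\sup_eS_p(re)$, which is finite. Let $K$ be the exponent of Lemma 2 if $\xi>1$, and let $K=p$ otherwise. In both cases $r^K\le CS^*$. We remove the forcing and the shear during $[0,\tau]$, and then apply (8).

*The forcing.* Write $\Theta=\Theta'+\Theta''$, where $\Theta'$ is the contribution of the forcing during $[0,\tau]$. Given the paths, $\Theta'$ is a centred Gaussian variable independent of $\Theta''$, with variance

$$
Q=\int_0^\tau\sum_{i,i'}w_iw_{i'}\,\chi(Y^i_s-Y^{i'}_s)\,ds . \tag{12}
$$

Since $\sum w_i=0$, $\sum|w_i|=2$, and $\chi$ is even and smooth, we have $Q\le C\rho^2\tau\le C\rho^{4-\xi}$. By (4), (7) and the first bound of Lemma 2,

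$$
\|\Theta''-\delta\theta\|_p\le Cr^{1+\omega}\le Cr^\omega(S^*)^{1/p}.
$$

Using $|\Phi(x)-\Phi(x')|\le p|x-x'|(|x|+|x'|)^{p-1}$ and Hölder's inequality, we obtain

$$
|\mathbb E\Phi(\Theta'')-S(re)|\le Cr^\omega S^*,\qquad \mathbb E|\Theta''|^p\le CS^*. \tag{13}
$$

*The shear.* By the strong Markov property and homogeneity, the expectations of $\Phi(\Theta'')$ and $|\Theta''|^p$, given the paths up to $\tau$, are functions $H$ and $H_+$ of $(\tau,Y_\tau)$. These functions do not depend on $e$. By (2), they satisfy $|H|\le H_+\le C$.

Girsanov's theorem gives

$$
\mathbb E\Phi(\Theta'')=\mathbb E^0_{y_e}[ZH],\qquad Z=e^{L-\langle L\rangle/2},\qquad L=-\int_0^\tau\sigma Y\cdot a(Y)^{-1}dY , \tag{14}
$$

where $\langle L\rangle$ is the quadratic variation. By (6), $\langle L\rangle\le C\rho^{2(2-\xi)}$. Hence $\|Z-1\|_q\le C_qr^{2\omega}$ for every $q$. Taking $q$ large, we see that the event $|Z-1|>r^\omega$ contributes at most $Cr^{K+1}$ to $\mathbb E^0|Z-1|$.

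Put $G(e)=\mathbb E^0_{y_e}H$ and $G_+(e)=\mathbb E^0_{y_e}H_+$. We have shown that

$$
|\mathbb E\Phi(\Theta'')-G(e)|\le r^\omega G_+(e)+Cr^{K+1}.
$$

For $\Phi=|\cdot|^p$, this and (13) give $G_+\le CS^*$. For either choice of $\Phi$ it follows that

$$
|S(re)-G(e)|\le Cr^\omega S^*. \tag{15}
$$

*The rotation.* The nonzero eigenvalues of $-\mathcal K$ on SO($d$) are at least one, so $|k_A-1|\le Ce^{-A}$ for $A\ge1$. Apply (8) to $H$. Replacing $k_A$ by $1$ there produces the spherical average $\bar G$. Splitting according to whether $A\ge A_*$, and using (10), we find

$$
|G(e)-\bar G|\le Ce^{-A_*}\bar G_++C\,\mathbb P^0(A<A_*)\le C(e^{-A_*}+r)S^* .
$$

Together with (15), this gives

$$
|S(re)-\bar S(r)|\le C(r^\omega+e^{-A_*})S^*.
$$

The case $S=S_p$ shows that $S^*\le2\bar S_p$ for small $r$. The theorem follows, with $\gamma_0=\min(\omega,c_K)$ when $\xi>1$. This number is universal because $K$ is. ∎

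### 4.3 Summary

The isotropic part dominates at every order and for every roughness.

For $\xi>1$ there is a further consequence. Hölder's inequality and the boundedness of all moments show that $\zeta_p$ is nondecreasing. By Lemma 2 it has a finite limit $\zeta_\infty$, which the even-order exponents approach. By Theorem 1, the exponents of the signed odd-order moments have lower limit at least $\zeta_\infty+\gamma_0$. Odd and even exponents therefore cannot saturate at a common value.

## 5 The higher sectors

### 5.1 General remarks

Theorem 1 gives the same gap to every sector. To obtain a hierarchy, we use the fact that the shear and the forcing can reach a high sector only by acting many times.

**Theorem 2.** *In the setting of section 2.1, let $1<\xi<2$. There is $\gamma>0$, depending only on $d$ and $\xi$, such that for every integer $p\ge1$ and every $j\ge1$ the structure function $S=\mathbb E(\delta\theta)^p$ satisfies*

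$$
S^{[j]}(r)\le C\,r^{\gamma j}\,\bar S_p(r).
$$

*Each of its anisotropic sectors therefore has exponent*

$$
\zeta_p^{(j)}\ge\zeta_p+\gamma j .
$$

*If $\chi=0$, the same holds for $S_p$ and $S_p^-$ at every real order $p\ge1$.*

### 5.2 Method and proof

It suffices to find universal $c_2>0$ and $j_0$ such that

$$
S^{[j]}(r)\le Cr^{c_2j}\qquad(j\ge j_0). \tag{16}
$$

Indeed, enlarge $j_0$ so that $c_2j_0\ge2K$. Lemma 2 then gives the theorem for $j\ge j_0$, and Theorem 1 gives it for $j<j_0$, with $\gamma=\min(c_2/2,\gamma_0/j_0)$.

*Expansion.* Fix $j\ge4$, and put $m=\lfloor j/4\rfloor$ and $J=j-2m\ge j/2$. Take $M=\lceil r^{-2j}\rceil$, so that $S=\mathbb E\Phi(\Theta)+O(r^j)$.

For integer $p$, expand $(\Theta'+\Theta'')^p$ and average over the Gaussian variable $\Theta'$. By (12) and (14), $\mathbb E\Phi(\Theta)$ is a finite linear combination of terms

$$
\mathbb E^0_{y_e}\big[ZQ^kH(\tau,Y_\tau)\big],\qquad |H|\le C .
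$$

If $\chi=0$, there is a single term of this form, with $k=0$, for any real $p$.

In $Z$ and $Q$, but not in $H$, replace $\sigma$ by $z\sigma$ and $\chi(x)$ by $\chi(zx)$. For $0\le z\le1$,

$$
\|\partial_z^iZ\|_2\le C\rho^{i(2-\xi)},\qquad|\partial_z^iQ|\le C\rho^i\le C\rho^{i(2-\xi)} .
$$

The Taylor polynomial of degree $m-1$ about $z=0$ therefore reproduces the value at $z=1$ with an error of at most

$$
C\rho^{m(2-\xi)}\le Cr^{\omega j/4}. \tag{17}
$$

Divide the $n$ stages into $2m$ consecutive blocks, each of at least $n/(4m)$ stages. Correspondingly, $Z=\prod_lZ_l$ and $Q=\sum_lQ_l$. By Leibniz's rule and the Markov property, the Taylor polynomial is a finite combination of terms

$$
(\mathcal T_1\cdots\mathcal T_{2m}H)(0,y_e). \tag{18}
$$

The operator $\mathcal T_l$ acts on functions of time and configuration. It takes the shear-free expectation across block $l$ with the weight

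$$
\partial_z^{\,i_l}\big(Z_lQ_l^{k_l}\big)\big|_{z=0},\qquad\text{where }\sum_li_l<m,\quad\sum_lk_l=k .
$$

Each $\mathcal T_l$ has norm at most $C$ on bounded functions. If $i_l=0$, the weight is either $1$ or $0$, since $Q_l$ vanishes at $z=0$. Every nonzero term (18) thus has at least $m$ blocks of weight $1$. We call these blocks *free*.

*Selection rule.* Say that $u(t,y)$ has degree less than $J$ if, for each $(t,y)$, the function $h\mapsto u(t,hy)$ is a polynomial of degree less than $J$ in the entries of the rotation $h$.

Rotating a path by $h$ replaces $\sigma$ by $h^{\mathsf T}\sigma h$, and $\chi(x)$ by $\chi(hx)$, in the weight. Hence $\mathcal T_l$ raises the degree by at most $2i_l$. Also, $P_j$ annihilates $e\mapsto u(0,y_e)$ when $u$ has degree less than $j$, because sector $j$ does not occur in tensors of lower rank.

Let $\Pi$ be the orthogonal projection on the group that removes the polynomials of degree less than $J$. It acts on $u$ by convolution over rotations, and it does not raise degrees. The function $(1-\Pi)u$ has degree less than $J$, so it still has degree less than $j$ after the remaining operators in (18) have acted. Under $P_j$ we may therefore replace each free $\mathcal T_l$ by $\mathcal T_l\Pi$.

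*Damping.* A representation of SO($d$) with highest weight $(\mu_i)$ occurs in tensors of rank $\sum|\mu_i|$. Its Casimir eigenvalue is $\sum\mu_i(\mu_i+d-2i)\ge\sum\mu_i^2$. On the range of $\Pi$, the eigenvalues are thus at least $J^2/d$. In the supremum norm it follows that

$$
\|e^{A\mathcal K}\Pi\|\le C_J\,e^{-J^2A/d}.
$$

For $A\le1$ this uses only the boundedness of $\Pi$. For $A\ge1$ it follows from the eigenfunction expansion of the heat kernel.

Choose $j_0$ so that $J^2/d\ge s_0$ for $j\ge j_0$. By (8) and (9), each free block satisfies

$$
\|\mathcal T_l\Pi\|\le C\exp\Big(-\frac{c_1J}{\sqrt d}\cdot\frac{n}{4m}\Big).
$$

There are at least $m$ such blocks. The projection of (18) is therefore at most $C\exp(-c_1jn/(8\sqrt d))$. Since $n$ is at least a universal multiple of $\log(1/r)$, this and (17) prove (16). ∎

### 5.3 Summary

For $\xi>1$, the gap grows at least linearly with $j$. The slope of the bound is independent of the order and of the source of anisotropy. Linear growth is also what one finds in the exact second-order zero modes [11, 13], whose exponents behave as $j\sqrt{(d-1+\xi)/(d-1)}$ for large $j$.

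## 6 Conclusions

The dominance of the isotropic sector, inferred in Ref. [2] from velocity data up to order six, holds at all orders for the Kraichnan scalar. For $1<\xi<2$, relative anisotropy decays as a power of the scale, with a rate bounded below uniformly in the order and increasing with the sector index. This is compatible with large normalized odd moments, since those compare moments of different orders.

The results have limits. They concern a passive scalar in a velocity field that is white in time, and prove nothing about the Navier–Stokes velocity. We have not computed $\gamma$. The prefactors depend on the order, so higher orders may need smaller scales before isotropy becomes visible. For $\xi\le1$, the rate proved here is slower than any power.

## Appendix A. Expansion of the cloud for $\xi>1$

We prove Lemma 1(a). In appendices A and B, $n$ is a running index and all constants are universal.

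### A.1 Smooth approximating flows

Measure lengths in units of $R$ and times in units of $R^{2-\xi}$. The spectrum is then at most $|k|^{-d-\xi}$, and the diffusivity is at most $(\ell/R)^\xi$. Place the first particle at the origin.

Let $W^n$ be the part of $W$ with $|k|\le2^n$. Subtract the uniform term $W^0(0,t)$ from the velocity, which leaves the generator of $Y$ unchanged. Let $\varphi^n_{s,t}$ be the Itô flow of $W^n-W^0(0,\cdot)$. It is a flow of smooth diffeomorphisms [22].

For $i\ge1$, the variance rate of $\nabla^iW^n$ is at most $C2^{n(2i-\xi)}$. That of $W-W^n$ is at most $C2^{-n\xi}$. Consider a time interval starting at $s$, of length $\delta\,2^{-n(2-\xi)}$ with $\delta\le1$. The Burkholder and Gronwall inequalities, applied successively to the equations for the derivatives of the flow, give

$$
\Big\|\sup_t\big(|\nabla\varphi^n_{s,t}-I|+2^{-n}|\nabla^2\varphi^n_{s,t}|+2^{-2n}|\nabla^3\varphi^n_{s,t}|\big)(x)\Big\|_q\le C_q\,\delta^{1/2}, \tag{19}
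$$

uniformly in $x$. Here $\nabla^i$ denotes the tensor of $i$th derivatives.

### A.2 An event of high probability

Choose $n_*$ with $2^{-n_*-1}<\ell/R\le2^{-n_*}$. At level $n\le n_*$, divide $[0,\alpha]$ into $2^n$ equal intervals. For these intervals $\delta=\delta_n=\alpha2^{-2\beta n}$. Put $\varepsilon_n=\varepsilon_02^{-\beta n/2}$, with $\varepsilon_0$ so small that $\sum_n\varepsilon_n\le\frac1{20}$.

On each interval of level $n$, with left endpoint $s$, consider the following quantities:

1. $\nabla\varphi^n_{s,t}(x)-I$, for $|x|\le2$;
2. $2^n\big(\varphi^{n+1}_{s,t}(x)-\varphi^n_{s,t}(x)\big)$, for $|x|\le2$;
3. at level $0$ only, $\varphi^0_{0,t}(x)-x$, for $|x|\le2$;
4. at level $n_*$ only, $2^{n_*}\big(X^i_t-\varphi^{n_*}_{s,t}(X^i_s)\big)$, for each particle.

For fixed $x$ or $i$, each is a martingale $u$ starting at zero, with variance rate at most $C2^{n(2-\xi)}(1+|u|^2)$. For the fourth, this uses the fact that the diffusivity is at most $2^{-n_*\xi}$. Stopping at $|u|=1$ and applying the exponential martingale inequality gives

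$$
\mathbb P\big(\sup_t|u|>\varepsilon_n/2\big)\le Ce^{-c\varepsilon_n^2/\delta_n}\le C\exp(-c\,2^{\beta n}/\alpha). \tag{20}
$$

For the first three quantities we need a supremum over $x$. On a cube $\mathcal Q$ of side $2^{-n}$, apply the Sobolev embedding of $W^{1,2d}$ in $L^\infty$ to the function $\min\{1,(2|u|/\varepsilon_n-1)_+\}$. This gives

$$
\mathbf 1_{\{\sup_{\mathcal Q}|u|>\varepsilon_n\}}\le\frac{C\varepsilon_n^{-2d}}{|\mathcal Q|}\int_{\mathcal Q}\mathbf 1_{\{|u|>\varepsilon_n/2\}}\big(1+|2^{-n}\nabla u|^{2d}\big)\,dx .
$$

Take the supremum over $t$ and then the expectation. All moments of $\sup_t2^{-n}|\nabla u|$ are bounded by (19), which holds equally for $\delta\le2$. By Cauchy–Schwarz and (20), the probability of exceeding $\varepsilon_n$ somewhere in $\mathcal Q$ is at most $C\varepsilon_n^{-2d}\exp(-c2^{\beta n}/\alpha)$.

Now sum over cubes, intervals, levels and particles. Every listed quantity is at most its $\varepsilon_n$, except with probability at most

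$$
C\sum_n2^{Cn}e^{-c2^{\beta n}/\alpha}+CN2^{n_*}e^{-c2^{\beta n_*}/\alpha}.
$$

Since $\log N\le2^{\beta(n_*+1)}$, this is at most $Ce^{-c/\alpha}$ for small $\alpha$. For the remaining $\alpha\le1$, the bound holds after enlarging $C$.

### A.3 Recursion over scales

Work on the event just constructed, up to time $\alpha$ or the first exit of a particle from the unit ball. For a given particle, let $E_n$ be the largest value of $|X_t-\varphi^n_{s,t}(X_s)|$ over the intervals of level $n$. The fourth bound gives $2^{n_*}E_{n_*}\le\varepsilon_{n_*}$.

An interval of level $n$ consists of two intervals of level $n+1$. By the first bound, the error made in the first half is magnified by at most $1+\varepsilon_{n+1}$ during the second half. This applies as long as $E_{n+1}\le1$, so that the points concerned lie in $|x|\le2$. The second bound controls the passage from $\varphi^{n+1}$ to $\varphi^n$. Hence

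$$
E_n\le(2+\varepsilon_{n+1})E_{n+1}+2^{-n}\varepsilon_n .
$$

Downward induction gives

$$
2^nE_n\le\Big(\sum_k\varepsilon_k\Big)\exp\Big(\sum_k\varepsilon_k\Big)\le\tfrac1{10},
$$

which also justifies the proviso. By the third bound, each particle moves by at most $E_0+\varepsilon_0\le\frac15$. No particle leaves the unit ball, and $|Y|\le\frac12+\frac25<1$ throughout $[0,\alpha]$. ∎

## Appendix B. Expansion of the cloud for arbitrary $\xi$

We prove Lemma 1(b), in the units of section A.1. Let $\lambda=2^{-n}$, $\varphi_t=\varphi^n_{0,t}$ and $t_*=\lambda^{2-2\xi/3}$. In (19) we then have $\delta=\lambda^{\xi/3}$.

Cover the unit ball by $C\lambda^{-d}$ cubes of side $\lambda$. Sobolev's inequality and (19), with $q$ large, show that

$$
|\nabla\varphi_t-I|+\lambda|\nabla^2\varphi_t|<\tfrac1{10}\qquad(|x|\le1,\ t\le t_*), \tag{21}
$$

except with probability at most $C_q\lambda^{-d}\delta^{q/2}\le C\lambda$.

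Each particle is driven by the field that generates $\varphi$, plus a martingale $\Xi$ containing the remaining modes and the molecular noise. This martingale is orthogonal to $W^n$ and has variance rate at most $C\lambda^\xi$. Let $U$ solve

$$
dU=(\nabla\varphi_t(U))^{-1}\big[d\Xi-\tfrac12\nabla^2\varphi_t(U):d\langle U\rangle\big],\qquad U_0=X_0 .
$$

By the Itô–Wentzell formula, $\varphi_t(U_t)$ satisfies the same equation as $X_t$, so the two coincide.

Stop when (21) fails or $U$ leaves the unit ball. Up to that time, and up to $t_*$, the total drift of $U$ is at most $C\lambda^{\xi-1}t_*=C\lambda^{1+\xi/3}$. Its quadratic variation is at most $C\lambda^\xi t_*=C\lambda^{2+\xi/3}$. The probability that it moves by $\frac1{10}$ is therefore at most $C\exp(-c\lambda^{-2-\xi/3})$.

If (21) holds and none of the $N$ processes $U$ moves that far, then $|Y|\le\frac{11}{10}\big(\frac12+\frac15\big)<1$ throughout $[0,t_*]$. ∎

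## Appendix C. Steady states

Let $d\ge3$, $\sigma=0$, $\eta^\xi\le\kappa$ and $|\chi(x)|\le C(1+|x|)^{-d-1}$. Start the scalar from a linear profile $\mathsf G\cdot x$, and suppose that $\mathsf G$ or $\chi$ is nonzero, so that (3) holds. We show that (2) holds at all later times, with constants independent of the time and of $\ell$. Theorems 1 and 2 then apply uniformly for times $t\ge1$, and hence to the steady structure functions.

Let $\mu_s$ be the law, given $W$, of a backward particle starting at $x$. The Lagrangian representation becomes

$$
\theta(x,t)-\mathsf G\cdot x=\int_0^t\!\!\int\mu_s(dx')\,\big[\mathsf G\cdot W(x',ds)+F(x',ds)\big].
$$

The trace of $\Gamma$ is a convolution of Bessel kernels, and decays exponentially, uniformly in $\eta\le1$. The matrix $\iint\Gamma\,d\mu_s\,d\mu_s$ is nonnegative, so it is bounded by its trace. The variance rate of the martingale above is therefore at most

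$$
\iint\psi(|x'-x''|)\,\mu_s(dx')\mu_s(dx''),\qquad\psi(s)=C(1+s)^{-d-1}.
$$

On radial functions, the separation of two particles has generator $s^{1-d}\partial_s\big(s^{d-1}\mathcal D(s)\partial_s\big)$, where

$$
\mathcal D(s)=2\kappa+e\cdot(\Gamma(0)-\Gamma(se))e\ge c\min(s^\xi,1).
$$

For $s\ge\eta$ this lower bound comes from the spectrum, and for $s<\eta$ from $\kappa\ge\eta^\xi$. Solving the radial Poisson equation shows that the expected remaining quadratic variation, given the past, never exceeds

$$
\int_0^\infty\frac{ds}{s^{d-1}\mathcal D(s)}\int_0^s s'^{\,d-1}\psi(s')\,ds'\le C\int_0^1s^{1-\xi}ds+C\int_1^\infty s^{1-d}ds=:C_*<\infty .
$$

By iterated conditioning, the $k$th moment of the total quadratic variation is at most $k!\,C_*^k$. Burkholder's inequality now gives (2).
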